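# Absence of singular continuous spectrum on complete surfaces of nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian of a complete noncompact surface of nonnegative Gaussian curvature has no singular continuous spectrum. In fact its spectrum is purely absolutely continuous. No symmetry, pole or decay of the curvature is assumed.

## Section A.

This section contains the problem and the known facts that we use. Let $M$ be a smooth, connected, complete, noncompact surface without boundary, with curvature $K\ge0$. Put $H=-\Delta$ in $L^2(M,dA)$, and let $E$ be its spectral resolution.

The spectrum of $H$ is $[0,\infty)$, see [LZ], and the question is its type. Yau conjectured that nonnegative sectional curvature excludes eigenvalues. Absence of eigenvalues was proved under rotational symmetry, or in the presence of a pole and further bounds [Ka, Es, EF, DG]. In arbitrary dimension the conjecture is false [X].

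Singular continuous spectrum is a separate matter, and on general manifolds it can be embedded in the absolutely continuous spectrum [JL]. The results known to us that exclude it, such as [Do, Ku], need pointwise asymptotic conditions on the end. We show in Section C that for surfaces the sign of $K$ is enough.

If $K\equiv0$, then $M$ is a plane, a cylinder or a Möbius band, and separation of variables gives pure absolute continuity. From now on $K\not\equiv0$.

**Proposition 1** ([CV, Hu]). *The measure $\mu=K\,dA/2\pi$ has mass at most $1$, and $M$ is isometric to $(\mathbb C,e^{2\varphi}|dz|^2)$ with*
$$\varphi(z)=\mathrm{const}+\int\log\frac{|z'|}{|z-z'|}\,d\mu(z').$$

The areas of unit balls in $M$ are bounded below [CK]. The heat kernel and gradient estimates of [LY] therefore give the next statement.

**Proposition 2.** *If $v=E([0,b])v$, then $\|v\|_\infty+\|\nabla v\|_\infty\le C_b\|v\|$.*

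**Proposition 3** (spectral averaging, see [CH]). *Let $V\ge0$ be bounded and let $E_\kappa$ be the spectral resolution of $H_\kappa=H+\kappa V$. If a Borel set $Z$ has Lebesgue measure zero, then $\sqrt V E_\kappa(Z)=0$ for almost every $\kappa$.*

We also use local elliptic estimates, Caccioppoli's inequality and unique continuation.

Put $z=e^\zeta$, $\zeta=x+i\theta$, and regard $\mu$ as a measure on the $\zeta$-cylinder. The metric becomes $e^{2\Phi}|d\zeta|^2$. By Proposition 1,
$$\Phi=\log L(x)+p(\zeta),\qquad p=G*\mu,\qquad G=\tfrac12e^{-|x|}-\log|1-e^{-|x|+i\theta}|,$$
$$(\log L)''=-\omega,\qquad \omega(x)=\tfrac12\int e^{-|x-x'|}d\mu(\zeta').$$
The function $s=(\log L)'$ decreases from $1$ to a limit $s_\infty\ge0$. With $r=\int_{-\infty}^xL$ the metric is $e^{2p}(dr^2+L^2d\theta^2)$. We regard $L,s,\omega$ as functions of either $x$ or $r$. Since $dL/dr=s$ and $|\omega_x|\le\omega$,
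$$0<\omega\le s\le L/r\le1,\qquad \int\omega\,dx\le1.\tag{1}$$

We write $D$ for the Euclidean gradient in $\zeta$, $\nabla$ for the Riemannian one, and $B(a,\rho)$ for Euclidean discs. For a point $\zeta_0=x_0+i\theta_0$ put $B=B(\zeta_0,1)$ and $L_0=L(x_0)$. Let $\nu$ be the restriction of $\mu$ to $3B$. Its mass $\alpha$ is $O(\omega(x_0))$. On $2B$,
$$p=U+p_0,\qquad U=-\int\log|\zeta-b|\,d\nu(b),\qquad |p_0|+|Dp_0|\lesssim\omega(x_0).$$
For fixed $q<\infty$ and large $x_0$, the inequalities of Jensen and Hölder give
$$p\ge-C\omega,\qquad \|e^{2p}-1\|_{L^q(2B)}+\|e^pDp\|_{L^1(2B)}\lesssim\omega(x_0),\tag{2}$$
with norms taken for $dx\,d\theta$. There is no uniform upper bound for $p$.

We identify vector fields with complex functions through the orthonormal frame $e^{-\Phi}\partial_x,\ e^{-\Phi}\partial_\theta$. For a symmetric tensor $T$ written in this frame,
$$T:\nabla Y=e^{-\Phi}\,[\,T:DY+T(iD\Phi,iY)\,].\tag{3}$$

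## Section B.

Here we prove three lemmas. The first controls the effect of the curvature by its mass alone, however it is concentrated.

Fix a compact interval $J\subset(0,\infty)$. Call a smooth function $u$ on $\mathbb R\times M$ *admissible* if its Fourier transform in $t$ is supported in $-J$, and it and all its derivatives are bounded over compact subsets of $M$. With $I$ the metric tensor, put
$$g=\Delta u-u_{tt},\qquad \mathfrak e=|u|^2+|u_t|^2+|\nabla u|^2,$$
$$\mathcal L=\tfrac12(|u_t|^2-|\nabla u|^2),\qquad T=\operatorname{Re}(du\otimes d\bar u)+\mathcal L\,I.$$

**Lemma 1.** *Let $x_0$ be large and $L_0\ge1$. The constants below depend only on $J$.*

*(i) Let $u$ be admissible, $\eta(t)=(1+|t-t_0|/L_0)^{-4}$ and $\mathcal E=\iint_{2B}\eta\,(|u_t|^2+L_0^2|g|^2)\,dA\,dt$. If $\mathcal A$ is real, supported in $\{|t-t_0|\le L_0\}\times B$, and $|\mathcal A|+L_0|\mathcal A_t|+|D\mathcal A|\le1$, then*
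$$\Big|\iint \mathcal A\,T(iDp,i)\,L_0e^{-\Phi}dA\,dt\Big|+\iint|\mathcal A|\,(|p|+\omega)\,\mathfrak e\,dA\,dt\lesssim\omega(x_0)\mathcal E .$$

*(ii) Let $v$ be real and smooth, $\sqrt\lambda\in J$ and $\mathcal E=\int_{2B}(v^2+L_0^2|\Delta v+\lambda v|^2)\,dA$. Then*
$$\int_B(|v|+|\nabla v|)^6dA\lesssim\frac{\mathcal E^3}{L_0^2},\qquad e^{-p(\zeta_0)}\Big|\int_B\frac{v^2\,dA}{\zeta-\zeta_0}\Big|\lesssim\mathcal E .$$

Proof. For (ii) take $u=e^{-it\sqrt\lambda}v$. We allow any positive integrable weight with $|\eta'|\lesssim\eta/L_0$ and $\eta(t)\lesssim(1+|t-t'|)^4\eta(t')$. In this proof $T,\mathcal L,\mathfrak e$ stand for their integrals against $\eta\,dt$, and $|u|,|g|$ for norms in $L^2(\eta\,dt)$.

*1. The basic identity.* Convolution with a Schwartz function is bounded in $L^2(\eta\,dt)$. Hence $|u_t|\asymp|u|$ and $|\Delta u|\lesssim|u|+|g|$. Multiply $u$ by a cutoff equal to $1$ on $B$ and supported in $\frac32B$. By Caccioppoli's inequality the new function satisfies $\int(\mathfrak e+L_0^2|g|^2)\,dA\lesssim\mathcal E$. Integration by parts in $t$ gives
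$$|\operatorname{div}T|+\big|2\mathcal L+\operatorname{div}\operatorname{Re}\langle u,\nabla u\rangle\big|\lesssim\gamma/L_0,\qquad \gamma=\mathfrak e+L_0|g|\,\mathfrak e^{1/2},\tag{4}$$
and $\int\gamma\,dA\lesssim\mathcal E$.

Write $\Phi=\log L_0+U+h$, where $|h|+|Dh|\lesssim1$. Put $d\tilde A=L_0e^{-\Phi}dA$ and $n_b=(\zeta-b)/|\zeta-b|$. By (3) and (4),
$$\int T:DY\,d\tilde A=\int d\nu(b)\int\frac{T(in_b,iY)}{|\zeta-b|}\,d\tilde A+O\Big(\int|Y|\gamma\,dA\Big).\tag{5}$$

Extend $u$ by zero from $2B$ to the plane. For $a\in\mathbb C$ and $\rho>0$ put
$$P(a,\rho)=-\int\log\max(\rho,|a-b|)\,d\nu(b),\qquad \ell(a,\rho)=L_0\rho\,e^{P(a,\rho)},$$
$$N(a,\rho)=\frac{L_0}{\ell(a,\rho)}\int_{B(a,\rho)}\mathfrak e\,dA .$$
We have $1-\alpha\le\partial\log\ell/\partial\log\rho\le1$, and $P$ changes by $O(\alpha)$ when $a$ moves by $O(\rho)$. On $B(a,\rho)$,
$$-\alpha\le U-P(a,\rho)\le\int\log\Big(1+\frac\rho{|\zeta-b|}\Big)d\nu(b).\tag{6}$$
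In particular $e^{-\Phi}\lesssim\rho/\ell$ there, and $\int_{B(a,\rho)}\mathfrak e\,d\tilde A\lesssim\rho N(a,\rho)$.

Let $k$ be a large constant, and define $\rho_a$ by $\ell(a,\rho_a)=k$. Constants that depend on $k$ are written $C_k$. In polar coordinates $\zeta=a+\rho e^{i\vartheta}$ put $T_{\vartheta\vartheta}=T(in_a,in_a)$ and $T_{\rho\vartheta}=T(n_a,in_a)$. Define
$$N=\mathcal E+\sup_{a,\ \rho\ge\rho_a}N(a,\rho),\qquad F=\sup\Big(\Big|\int_\Omega\frac{y\,T_{\vartheta\vartheta}}\rho\,d\tilde A\Big|+\Big|\int_\Omega\frac{y'\,T_{\rho\vartheta}}\rho\,d\tilde A\Big|\Big).$$
The second supremum is over all $a$, all annuli $\Omega$ centred at $a$, and $y\in\{1,\cos\vartheta,\sin\vartheta\}$. Both numbers are finite. We shall prove that $N+F\lesssim\mathcal E$. Write $\mathcal E'=\mathcal E+\alpha C_k(N+F)$.

*2. Small discs.* Let $I_a=\int_{B(a,2\rho_a)}(\mathfrak e+|g|^2)\,dA$, so that $I_a\le C_kN/L_0$. Rescale this disc to unit size. By (6) and Jensen's inequality, $e^{U-P}$ is bounded below and bounded in $L^{16}$. So $u$ and its Euclidean Laplacian have $L^{16/9}$ norms at most $C_kI_a^{1/2}$. The same bound then holds for $u$ in $W^{1,16}$ of the concentric disc of half the radius. Hölder's inequality yields, for all $\rho$,
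$$N(a,\rho)\le C_kN\min(1,\rho/\rho_a)^{1/2},\qquad \int_{B(a,\rho_a)}\mathfrak e^3dA\le C_kI_a^3 .\tag{7}$$
Summing over dyadic discs about $b$, we get
$$\frac{e^{-P(a,\rho)}}\rho\int_{B(a,\rho)}\log\Big(2+\frac\rho{|\zeta-b|}\Big)\mathfrak e\,dA\le C_kN,\qquad \int_{B(a,\rho)}\frac{\mathfrak e\,d\tilde A}{|\zeta-b|}\le C_kN\log(2+\ell(a,\rho)).\tag{8}$$

*3. The Lagrangian.* Let $\rho_0\ge\rho_a$, $|w|\lesssim\max(\rho,\rho_0)^{-1}$ and $|Dw|\lesssim\max(\rho,\rho_0)^{-2}$. Integrate $\int w\mathcal L\,d\tilde A$ by parts using (4), so that the derivative falls on $we^{-U-h}$. By (8), the dyadic piece of radius $\rho=2^j\rho_0$, $j\ge0$, contributes at most
$$C\ell^{-1}\big(N+\alpha C_kN\log(2+\ell)\big),\qquad \ell=\ell(a,\rho).$$
These values of $\ell$ are at least $k$ and grow geometrically. Hence
$$\Big|\int w\mathcal L\,d\tilde A\Big|\lesssim N/k+\mathcal E'.\tag{9}$$

*4. Radial multipliers.* Take $Y=\beta(\rho)y(\vartheta)n_a$ in (5), with $\beta=\min(\rho/\rho_0,1)$. Put $d=|a-b|$ and split the inner integral on the right into three parts.

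- On $B(b,d/2)$ replace $Y$ by $Y(b)$, with error $O(N(b,d/2))$. For a constant vector $\mathbf v$ we have $T(in_b,i\mathbf v)=yT_{\vartheta\vartheta}-y'T_{\rho\vartheta}$ in coordinates about $b$, where $y=\mathbf v\cdot n_b$. So what remains is $O(F)$.
- The rest of $B(a,2d)$ gives $O(N(a,2d))$.
- Outside $B(a,2d)$ we have $n_b/|\zeta-b|=n_a/\rho+O(d/\rho^2)$ and $T(in_a,iY)=\beta yT_{\vartheta\vartheta}$. Since $\beta$ is monotone, this part is $O(F+C_kN)$.

Thus
$$\frac1{\rho_0}\int_{\rho<\rho_0}(y\operatorname{tr}T+y'T_{\rho\vartheta})\,d\tilde A+\int_{\rho>\rho_0}\frac{yT_{\vartheta\vartheta}+y'T_{\rho\vartheta}}\rho\,d\tilde A=O(\mathcal E').\tag{10}$$
Now $\operatorname{tr}T=\frac12(|u_t|^2+|\nabla u|^2)+\mathcal L$ and $T_{\vartheta\vartheta}=|\nabla_{in_a}u|^2+\mathcal L$. For $y=1$ and $\rho_0\ge\rho_a$, (9) and (10) give
$$\frac1{\rho_0}\int_{\rho<\rho_0}\mathfrak e\,d\tilde A+\int_{\rho>\rho_0}\frac{|\nabla_{in_a}u|^2}\rho\,d\tilde A\lesssim N/k+\mathcal E'.\tag{11}$$
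Since $1\le e^{P-U}+|U-P|$, it follows from (6), (8) and (11) that $N\lesssim N/k+\mathcal E'$. Fix $k$ so large that $N\lesssim\mathcal E'$.

Annuli inside $B(a,\rho_a)$ contribute $O(N)$ to $F$, by (7). On an annulus outside this disc, the integral of $yT_{\vartheta\vartheta}/\rho$ is $O(\mathcal E')$ by (9) and (11), because smoothing the cutoff costs $O(N)$. Then (10), applied at the two radii, gives the same bound for $y'T_{\rho\vartheta}/\rho$. So $N+F\lesssim\mathcal E+\alpha(N+F)$. For large $x_0$ we conclude that $N+F\lesssim\mathcal E$.

*5. Conclusion.* The second term in (i) is bounded by (8). In the first term write $Dp=-\int n_b|\zeta-b|^{-1}d\nu(b)+O(\omega)$ and $\mathcal A(t,\zeta)=\mathcal A(t,b)+O(\eta|\zeta-b|)$. The function $\mathcal A(\cdot,b)$ is the difference of the allowed weights $\mathcal A(\cdot,b)+32\eta$ and $32\eta$. So each $b$ contributes $O(\mathcal E)$, by the bound for $F$. This proves (i).

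The radius $\rho_a$ varies by a bounded factor on $B(a,4\rho_a)$. So $B$ is covered by discs $B(a,\rho_a)$ whose doubles have bounded overlap. The first bound in (ii) follows from (7) and $I_a\lesssim\mathcal E/L_0$.

For the last bound note that, with $\rho=|\zeta-a|$ and $d=|a-b|$,
$$\int\Big|\log\frac{\max(\rho,d)}{|\zeta-b|}\Big|\,\frac{e^{-P(a,\rho)}\,\mathfrak e}{\rho}\,dA\lesssim\mathcal E.\tag{12}$$
Indeed, by (7) and (8) a dyadic ring contributes $O(\min(\rho/d,d/\rho)\,\mathcal E)$.

Let $a=\zeta_0$ and $y=\mathbf v\cdot n_a$, with $\mathbf v$ a unit vector. As $\operatorname{tr}T=|u_t|^2$, we must estimate $e^{-U(a)}\int y\operatorname{tr}T\,dA/\rho$. The function $w(\rho)=e^{P(a,\rho)-U(a)}$ decreases from $1$, and $-\rho w'=\nu(B(a,\rho))\,w$. By (12) we may replace $e^{-U(a)}dA$ by $e^{h(a)}w\,d\tilde A$. Next,
$$y\operatorname{tr}T=(yT_{\vartheta\vartheta}-y'T_{\rho\vartheta})+T(n_a,\mathbf v).$$
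The bracket contributes $O(F)$.

For the other term use (5) with $Y=\Theta(\rho)\mathbf v$, where $\Theta(\rho)=\int_{\min(\rho,2)}^2w(\rho')\,d\rho'/\rho'$. The error in (5) is $O(\mathcal E)$, because $\Theta$ grows at most logarithmically and $\int_{B(a,\rho)}\mathfrak e\,dA\lesssim\rho^{1/2}\mathcal E$. In the inner integral replace $\Theta(\rho)$ by $\Theta(\max(d,|\zeta-b|))$. By (12), with $a$ and $b$ interchanged, this costs $O(\mathcal E)$. What remains is $O(\Theta(d)F)$. Finally $\int\Theta(|a-b|)\,d\nu(b)=-\int_0^2w'\le1$. $\Box$

For real $u\in C_c^\infty(M)$ and $\lambda>0$, let $\psi$ be the logarithmic potential in the $z$-plane with $\Delta\psi=\lambda u^2$. Then
$$\psi_x-i\psi_\theta=\frac\lambda{2\pi}\int\frac{u^2\,dA(\zeta')}{1-e^{\zeta'-\zeta}}.\tag{13}$$
The kernel is $(\zeta-\zeta')^{-1}+O(1)$ near $\zeta$, and $\mathbf 1_{x'<x}+O(e^{-|x-x'|})$ elsewhere.

**Lemma 2.** *Let $g=\Delta u+\lambda u$, and let $S$ be the trace-free part of $du\otimes du+\operatorname{Hess}\psi$. Then*
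$$\int\Big(|S|^2+\frac{K|\nabla u|^4}{4\lambda}\Big)\le\int\Big(-2g\,\nabla u\cdot\nabla\psi+\frac{g^2|\nabla u|^2}{4\lambda}-\frac{gu}2(\lambda u^2+3|\nabla u|^2)\Big).\tag{14}$$

Proof. Put $y=|\nabla u|$ and $T=du\otimes du+\frac12(\lambda u^2-y^2)I$, and mark trace-free parts by $\circ$. We have $\operatorname{div}T=g\,du$, $\operatorname{tr}T=\lambda u^2$ and $|T^\circ|^2=y^4/2$. Therefore
$$\int T^\circ:\operatorname{Hess}^\circ\psi=-\tfrac12\lambda^2\int u^4-\int g\,\nabla u\cdot\nabla\psi .$$
Integrate Bochner's formula for $\psi$ against a cutoff $\chi(x/X)$ and let $X\to\infty$. The cutoff term is $O(1/X)$, since $\nabla\psi$ is bounded. As $K\ge0$, we get $\int|\operatorname{Hess}^\circ\psi|^2\le\frac12\lambda^2\int u^4$. Hence
$$\int|S|^2\le\tfrac12\int(y^4-\lambda^2u^4)-2\int g\,\nabla u\cdot\nabla\psi .$$

Where $y\ne0$, let $u_{jk}$ be the Hessian of $u$ in an orthonormal frame whose first vector is $\nabla u/y$. Integration by parts gives $\int y^4=-\int uy^2(3\Delta u-2u_{22})$ and $3\int u^2y^2=-\int u^3\Delta u$. So
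$$\int(y^4-\lambda^2u^4)=2\int uy^2u_{22}-\int gu(\lambda u^2+3y^2).$$
Bochner's formula for $u$, multiplied by $y^2$ and integrated, gives
$$\int y^2u_{22}\Delta u=\int y^2(u_{12}^2+u_{22}^2)+\tfrac14\int Ky^4 .$$
Since $gu_{22}\le u_{22}^2+g^2/4$, it follows that $4\lambda\int uy^2u_{22}\le\int(g^2y^2-Ky^4)$. Substitution proves (14). $\Box$

**Lemma 3.** *Let $y''+qy=h$ on $[r_1,\infty)$, where all functions are real, $y,y',h\in L^2$, and $q\in C^1$ is bounded and nondecreasing. Put $\mathsf e=2\int_{r_1}^\infty|hy'|$. Then for $r>r_1$*
$$(y'^2+qy^2)(r)+\int_r^\infty q'y^2\le\mathsf e,$$
$$|y(r)|\le|y(r_1)|+(r-r_1)\sqrt{\mathsf e},\qquad |y'(r)|\le\sqrt{\mathsf e}+\frac{|y(r_1)|}{r-r_1}.$$

Proof. The first inequality follows from $(y'^2+qy^2)'=q'y^2+2hy'$. It even holds with $\mathsf e(r)=2\int_r^\infty|hy'|$ on the right. So $y'(r)^2\le\mathsf e(r)$ if $q(r)\ge0$. Now let $q(r)<0$ and, after a change of sign, $y'(r)>0$.

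Suppose $y(r)\ge0$. Move to the right until $y'$ or $q$ vanishes, or to infinity. Along the way $(y'^2)'\ge-2|hy'|$, so again $y'(r)^2\le\mathsf e(r)$. Thus $|y'|\le\sqrt{\mathsf e}$ wherever $|y|$ increases, which gives the second inequality.

Suppose $y(r)<0$ and $y'(r)^2>\mathsf e$. Moving to the left, we have $(y'^2)'\le2|hy'|$ as long as $y'>0$. Hence $y'\ge(y'(r)^2-\mathsf e)^{1/2}$ on all of $[r_1,r]$. Integration gives the third inequality. $\Box$

## Section C.

We can now prove the main result.

**Theorem.** *The Laplacian of a complete noncompact surface with $K\ge0$ has no singular continuous spectrum. Moreover, its whole singular subspace is trivial.*

Proof. Zero is not an eigenvalue, because the area is infinite. Fix a small absolute constant $\varepsilon>0$, to be specified in part 3. Parts 1 and 2 treat the case
$$\limsup_{r\to\infty}\,rs/L>\varepsilon,\tag{15}$$
and part 3 treats the opposite case.

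Assume (15). Then $L\to\infty$, for otherwise $s$ would be decreasing and integrable in $r$, and $rs\to0$. Suppose that the theorem fails. Then there are a compact null set $Z\subset(0,\infty)$ and a vector $\phi=E(Z)\phi\ne0$. Choose $J$ with $\sqrt Z$ in its interior.

**1. Singular states have zero speed.** We prove that for every $c>0$
$$\lim_{\tau\to\infty}\frac1\tau\int_{2\tau}^{3\tau}\!\!\int_{r>c\tau}|e^{-it\sqrt H}\phi|^2\,dA\,dt=0.\tag{16}$$

Consider admissible $u$ that solve the wave equation outside a fixed compact set and have $\|u\|_*=\sup_t\|u(t)\|_{H^1}<\infty$. Let $u_1,u_2$ be the derivatives along our frame. Put $j=\operatorname{Re}\bar u_tu_1$ and $e_0=\frac12(|u_t|^2+|\nabla u|^2)$. For $0<c<1/2$ and large $\Lambda$ set
$$f=\max\big(\tfrac12,\,1-\Lambda(s-s_\infty)\big),\qquad \varrho=\int_0^rf\,dr,\qquad \sigma=\varrho/t .$$

Take a smooth $a(\sigma)\ge0$, positive exactly on $(c,3)$, with $a'\ge\Lambda a$ for $\sigma\le2$. Take a smooth nondecreasing $b_1$ that vanishes for $\sigma\le3/2$ and is constant for $\sigma\ge4$. Define $b$ by $b'=\sigma a'+b_1'$ and $b(0)=0$, and put
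$$Q(t)=-\int(faj+be_0)\,dA .$$
Then $|Q|\lesssim\|u\|_*^2$. For large $t$, the wave equation and (3) give
$$Q'=\Pi+\int w\mathcal L\,dA+\int fa\,T(iDp,i)e^{-\Phi}dA+O\Big(\frac1t\int_{c\le\sigma\le4}|p|\,\mathfrak e\,dA\Big),$$
where
$$\Pi=\int\Big[\frac{a'}t|fu_1+\sigma u_t|^2+\frac{b_1'}t(\sigma e_0+fj)+\frac aL\big(\Lambda\omega|u_1|^2+fs|u_2|^2\big)\Big]dA,$$
$$w=\frac{a'}t(f^2-\sigma^2)+\frac aL(\Lambda\omega+fs).$$
The last error in $Q'$ comes from replacing $|\nabla r|=e^{-p}$ by $1$.

Multiply by a function $\beta(t)\in[0,1]$ with compact support in $[\tau,\infty)$ and $t|\beta'|\lesssim1$. We claim that
$$\Big|\int\beta(Q'-\Pi)\,dt\Big|\le C\iint\beta a\frac\omega L|u_t|^2+C'\iint_{r>\tau/C'}\frac\omega r\Big(1+\frac{|t|}r\Big)^{-2}|u_t|^2+\frac{C'}\tau\|u\|_*^2,\tag{17}$$
where $C$ depends only on $J$, while $C'$ may depend on all our choices.

For the Lagrangian term use $2\mathcal L=\partial_t\operatorname{Re}\bar uu_t-\operatorname{div}\operatorname{Re}\bar u\nabla u$ and integrate by parts. By (1), once $L\ge\Lambda$, the space-time gradient of $\beta w$ is at most $C't^{-2}+C\beta a\omega/L$. The first summand gives the last term of (17).

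For everything else take a partition of unity by sets $\{|t-t_0|\le L_0\}\times B$, and apply Lemma 1(i) on each. Only sets with $|t_0|\lesssim r$ and $r\gtrsim\tau$ occur. The coefficient has norm, in the sense of that lemma, at most $C\sup\beta a+C'L/r$. At any point of $\mathbb R\times2B$ this is bounded by
$$C\beta a+C'(L/r)(1+|t-t_0|/L).$$
Summation against the weights $\eta$ gives (17).

A dyadic interval of $r$ has $x$-length at least $\log2$. By (1) and $|\omega_x|\le\omega$, the suprema of $\omega$ over these intervals are summable. So the last two terms in (17) are at most $\delta_\tau\|u\|_*^2$, where $\delta_\tau\to0$.

On $c\le\sigma\le2$ we have $a'/t\ge c\Lambda a\omega/L$ and $c|u_t|\le|fu_1+\sigma u_t|+|u_1|$. On $\sigma\ge3/2$ we have $\sigma e_0+fj\ge e_0/2$. Choose $\Lambda$ large, and then $b_1'$ large on $[2,3]$. Now $\Pi$ is a nonnegative form, and the first term on the right of (17) is at most $\frac12\int\beta\Pi$. Since $Q$ is bounded,
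$$\int_{\tau_0}^\infty\Pi\,dt\lesssim\|u\|_*^2 .\tag{18}$$

Let $\beta_0$ increase smoothly from $0$ to $1$ on $[1,4]$, with $\beta_0'>0$ on $[2,3]$. Put
$$Q_\tau(u)=\tau^{-1}\int\beta_0'(t/\tau)Q(t)\,dt,\qquad [u]_\tau^2=\int_\tau^\infty\Pi\,dt+\delta_\tau\|u\|_*^2 .$$
The seminorm $[u]_\tau$ is $O(\|u\|_*)$ and tends to zero. By (17) and polarization,
$$|Q_{\tau'}(u,v)-Q_\tau(u,v)|\lesssim[u]_\tau\|v\|_*\qquad(\tau'>\tau).\tag{19}$$
So there is a bounded limit form $Q_\infty$. It is invariant under a common time shift of $u$ and $v$, because a fixed shift changes $Q_\tau$ by $O(1/\tau)$.

Take $0\le V\in C_c^\infty(M)$, $V\not\equiv0$. Then $E_\kappa(Z)=0$ for almost every $\kappa>0$. Indeed, let $\phi'=E_\kappa(Z)\phi'$ with $\kappa$ as in Proposition 3. The function $\cosh(y\sqrt{H_\kappa})\phi'$ solves an elliptic equation on $\mathbb R\times M$ and vanishes where $V>0$. So it is zero.

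The form $Q_\infty(e^{-it\sqrt H}\,\cdot\,,e^{-it\sqrt{H_\kappa}}\,\cdot\,)$ defines a bounded operator between the spectral subspaces of $\sqrt H$ and $\sqrt{H_\kappa}$ for $J$. This operator intertwines the two unitary groups, and hence their spectral projections. Put
$$u=e^{-it\sqrt H}H^{-1/2}\phi,\qquad u_\kappa=e^{-it\sqrt{H_\kappa}}\chi(\sqrt{H_\kappa})H^{-1/2}\phi,$$
where $\chi$ is continuous, supported in $J$ and equal to $1$ on $\sqrt Z$. Then $Q_\infty(u,u_\kappa)=0$ for almost every $\kappa>0$. For fixed $\tau$, norm resolvent convergence gives $Q_\tau(u,u_\kappa)\to Q_\tau(u)$ as $\kappa\to0$. The convergence in (19) is uniform in $\kappa\in[0,1]$. Hence $Q_\infty(u)=0$.

Finally,
$$Q=\int\Big[\Big(\int_0^\sigma a-b_1\Big)|u_t|^2-a\operatorname{Re}\bar u_t(fu_1+\sigma u_t)+b\mathcal L\Big]dA .$$
By (2), $|\nabla\varrho|\le5/4$ outside a compact set. So the energy in $\{\sigma\ge3/2\}$ tends to zero, by finite speed of propagation. The second term contributes $o(1)$ to $Q_\tau$, by (18). The third contributes $O(1/\tau)$, after integration by parts. Therefore the average of $\int_{\sigma>2c}|u_t|^2dA$ over $[2\tau,3\tau]$ tends to zero. As $c$ is arbitrary, (16) follows.

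**2. No state has zero speed.** By (15) there is a sequence $R\to\infty$ with $Rs_R\ge\varepsilon L_R$, where $s_R,L_R$ are the values at $r=R$. Fix $\delta>0$ and $0\ne\beta\in C_c^\infty(2,3)$. Put $\tau=R/\delta$ and
$$v_\xi=\int\beta(t/\tau)e^{it(\xi-\sqrt H)}\phi\,dt .$$
By Plancherel's theorem and (16),
$$\int\|v_\xi\|^2d\xi\asymp\tau,\qquad \int\|(\sqrt H-\xi)v_\xi\|^2d\xi\lesssim\frac1\tau,\qquad \int\|\mathbf 1_{r>R/8}\,v_\xi\|^2d\xi=o(\tau).$$
So for large $R$ some $v=v_\xi\ne0$ satisfies
$$R\|(\sqrt H-\xi)v\|+\|\mathbf 1_{r>R/8}\,v\|\lesssim\delta\|v\| .$$

Take the larger of its real and imaginary parts, and cut it off between $r=R/4$ and $r=R/2$. By (1) and (2) the cutoff has gradient $O(R^{-1})$ and Laplacian $O(R^{-2})$. Apply Caccioppoli's inequality and Proposition 2, and let $\delta\to0$ slowly. We obtain real smooth $u\ne0$, supported in $\{r\le R/2\}$, and $\sqrt\lambda\in J$ such that
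$$\|g\|=o(\|u\|/R),\qquad \|\nabla u\|_\infty\lesssim\|u\|,\qquad g=\Delta u+\lambda u .$$
We show that this is impossible.

Let $m(r)$ be the integral of $\lambda u^2$ over the disc bounded by the level $r$. Normalize $u$ by $\max_{r\ge1}m/L^{3/4}=1$. Let the maximum be attained at $r_1\le R/2$, and put $L_1=L(r_1)$. Then
$$\|u\|^2\lesssim L_R^{3/4},\qquad \|g\|=o(s_RL_R^{-5/8}).$$

On discs $B$ meeting $\{r\le R\}$, the quantities in Lemma 1(ii) satisfy $\mathcal E\lesssim L_0^{3/4}$. For a cover with bounded overlap they satisfy $\sum\mathcal EL_0^{-1/2}\lesssim L_R^{1/4}$. Formula (13), Lemma 1(ii) and the inequality $s\le1$ give $|\nabla\psi|\lesssim L^{-1/4}$ for $1\le r\le R$. On the fixed compact set where Lemma 1 does not apply, $u$ is bounded in $H^2$ and $\nabla\psi$ is bounded. Therefore
$$\int\big(|\nabla u|^2|\nabla\psi|^2+(|u|+|\nabla u|)^6\big)\,dA\lesssim L_R^{1/4},$$
and Lemma 2 gives
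$$\int(|S|^2+K|\nabla u|^4)\,dA\lesssim\|g\|L_R^{1/8}+\|g\|^2\|u\|^2=o(s_RL_R^{-1/2}).\tag{20}$$

Suppose that $r_1$ stays bounded along a subsequence. A further subsequence converges locally to a nonzero solution of $\Delta u+\lambda u=0$, $\lambda>0$, with $K|\nabla u|^4=0$. This solution vanishes on the open set $\{K>0\}$, contrary to unique continuation.

So $r_1\to\infty$. By concavity $L_R\ge(1+\varepsilon/2)L_1$. Take $\chi\in C_c^\infty(1,1+\varepsilon/2)$ that rises from $0$ to $1$ very near the left end and falls back very near the right end. For $r\ge r_1$ we have $L_1^{3/4}/L\le m/L\le L^{-1/4}$. Hence
$$\int\chi(L/L_1)\,d(m/L)\le-c_\varepsilon L_1^{-1/4},\qquad c_\varepsilon>0.\tag{21}$$

On the other hand, $\int\psi_x\,d\theta=m$ and
$$2e^{2\Phi}S_{11}=u_x^2-u_\theta^2+\psi_{xx}-\psi_{\theta\theta}-2\Phi_x\psi_x+2\Phi_\theta\psi_\theta .$$
Integrate this against $w=\chi(L/L_1)/L$. Since $\Phi_x=s+p_x$,
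$$2\int wS_{11}\,dA\le2\int\chi\,d(m/L)+\int w(|\nabla u|^2-\lambda u^2)\,dA+C\int\chi\,e^p|Dp|\,|\nabla\psi|\,dx\,d\theta .$$
The last term is $o(L_1^{-1/4})$, by (1) and (2). The middle term equals $-\int(u\nabla u\cdot\nabla w+wug)\,dA$. It is also $o(L_1^{-1/4})$, because $|\nabla w|\lesssim L_1^{-2}$.

On the support of $w$ we have $s\ge s_R$, so $\int w^2dA\lesssim1/s_R$. By (20) the left side is $o(L_R^{-1/4})$. This contradicts (21), and the case (15) is complete.

**3. Narrow ends.** If (15) fails, then $L\lesssim r^{2\varepsilon}$ and $s\lesssim r^{2\varepsilon-1}$ for large $r$. We take $\varepsilon$ so small that every exponent $C\varepsilon$ below is less than $1/10$.

Suppose that the spectral measure of some real $\phi\in C_c^\infty(M)$ has a singular part. By de la Vallée Poussin's theorem, its symmetric derivative is infinite at some $\lambda>0$. Let $u_n$ be a multiple of $E([\lambda-\frac1n,\lambda+\frac1n])\phi$, and put $g_n=\Delta u_n+\lambda u_n$. Then $\|u_n\|\|g_n\|=o(\langle u_n,\phi\rangle^2)$. Fix a large $R_0$ and normalize $u_n$ in $L^2(\{r\le4R_0\})$. It follows that
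$$\delta_n=\|u_n\|\|g_n\|\to0,\qquad \|g_n\|\to0 .$$

Drop the index $n$ and put $W=\sqrt L\,u$. Primes now denote $r$-derivatives, and $|\cdot|_2$ is the norm in $L^2(d\theta)$. The equation reads
$$W''+L^{-2}W_{\theta\theta}+\lambda W=\mathcal VW+h_0,$$
$$\mathcal V=-\frac{2\omega+s^2}{4L^2}-\lambda(e^{2p}-1),\qquad h_0=\sqrt L\,e^{2p}g .$$

Since $\omega\,dx=-ds$, we have $\int_{r>R}\omega L^4dx\lesssim R^{-1+C\varepsilon}$. By (2) and Proposition 2, $\int_{R_0}^\infty|h_0|_2^2\,dr\lesssim\|g\|^2$. The functions $W$, $W'$, $W_\theta/L$ and $\mathcal VW$ are square integrable on $r>R_0$, with norms $O(\|u\|)$. Put
$$\Gamma_R(W)=\sup_{r>R}|W'|_2^2+\int_R^\infty sL^{-3}\big(|W|_2^2+|W_\theta|_2^2\big)\,dr .$$
By (1) and (2), $\int_R^\infty|\mathcal V|_2^2L^3s^{-1}dr\lesssim R^{-1+C\varepsilon}$. Sobolev's inequality on the circle then gives
$$\int_R^\infty|\mathcal VW|_2\,|W'|_2\,dr\lesssim R^{-1/3}\,\Gamma_R(W).\tag{22}$$

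Let $\tilde W$ be $W$ multiplied by a cutoff that vanishes for $r\le R$ and equals $1$ for $r\ge2R$. Apply Lemma 3 to its real Fourier coefficients, with $q=\lambda-l^2/L^2$ and $q'=2l^2s/L^3$. For $l=0$ use $q=\lambda$ and $\int^\infty sL^{-3}dr<\infty$. Summing over $l$, we find that $\Gamma_R(\tilde W)$ is finite and
$$\Gamma_R(\tilde W)\lesssim R^{-1/3}\Gamma_R(\tilde W)+\delta_n+\frac{\mathcal B(R)^2}{R^2},\qquad \mathcal B(R)=\sup_{R\le r\le2R}\big(|W|_2+R|W'|_2\big).$$
For $R\ge R_0$ the first term is absorbed. Using (22) again,
$$\Gamma_{2R}(W)\lesssim\delta_n+\frac{\mathcal B(R)^2}{R^2},\qquad \int_{2R}^\infty|\mathcal VW+h_0|_2\,|W'|_2\,dr\lesssim\delta_n+\frac{\mathcal B(R)^2}{R^{7/3}}.\tag{23}$$

The first bound, with $R=R_0$, shows that the $u_n$ are locally bounded in $L^2$. So a subsequence converges in $H^2_{\rm loc}$ to a solution $u\ne0$ of $\Delta u+\lambda u=0$.

Apply Lemma 3 with $r_1=2R$, use the second bound in (23), and let $n\to\infty$. For the limit function put
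$$\mathcal D(R)=|W(2R)|_2+CR^{-1/6}\mathcal B(R).$$
We obtain $|W(r)|_2\le\mathcal D(R)$ on $[2R,8R]$, and $\mathcal B(4R)\lesssim\mathcal D(R)$. Therefore $\mathcal D(4R)\le(1+C'R^{-1/6})\mathcal D(R)$, so $\mathcal D$ and $\mathcal B$ are bounded. Thus
$$|u|_2\lesssim1,\qquad |u_r|_2\lesssim1/r .$$
Elliptic estimates for $u_{xx}+u_{\theta\theta}=-\lambda L^2e^{2p}u$, together with (2), also give $|u|+|Du|\lesssim r^{C\varepsilon}$.

Now apply Lemma 2 to $\chi(r/R)u$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The corresponding $g$ is supported in $R\le r\le2R$, and $|e^{2p}g|_2\lesssim R^{-2}$. Hence
$$\int|g|\,dA\lesssim R^{-1+C\varepsilon},\qquad \int g^2dA\lesssim R^{-3+C\varepsilon},\qquad \int|g|\,|(\chi u)_r|\,dA\lesssim R^{-2+C\varepsilon}.$$
On this region (13) gives $|\psi_r|\lesssim R^{1+C\varepsilon}$ and $|\psi_\theta|\lesssim R^{C\varepsilon}$. So the right side of (14) is $O(R^{-1+C\varepsilon})$. Letting $R\to\infty$ we get $K|\nabla u|^4=0$. As in part 2 this forces $u=0$, a contradiction. $\Box$

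**Remark 1.** The theorem covers every complete noncompact smooth convex surface in $\mathbb R^3$. The curvature may be unbounded and concentrated near a sparse sequence of points, so the pointwise hypotheses of [Do, Ku] need not hold. The argument treats the singular subspace as a whole and so excludes eigenvalues too. By [X], the statement cannot hold in all dimensions.

**Remark 2.** Several tools are adapted from earlier work. The radial multipliers in Lemma 1 go back to Morawetz [Mo], and their use for bounds uniform over discs to Perthame and Vega [PeV]. Multipliers built from the density of the solution, as in Lemma 2, appear in bilinear virial identities [PlV]. Estimate (18) is of the type introduced by Graf [Gr], and $Q_\infty$ plays the role of a Deift–Simon wave operator [DS].

**Open problems.**

1. Can a complete surface with $\int|K|\,dA<\infty$ and quadratic area growth on every end have singular continuous spectrum? Lemma 2 uses the sign of $K$ in an essential way.

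2. In the case (15), is the spectral density of every $\phi\in C_c^\infty(M)$ locally bounded on $(0,\infty)$? Our argument gives no such bound.
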